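\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\re}{\operatorname{Re}}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem*{mainthm}{Main theorem}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title{Rotating vortex patches with acute corners}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which angles smaller than $\pi$ can appear at a corner of a bounded rotating vortex patch for the planar Euler equations. For each angular velocity $\Omega\in(0,\frac12)$ they are exactly the right angle and an explicit sequence of acute angles $\alpha_m(\Omega)$, $m\geq3$. As $\Omega$ runs over this interval, every acute angle occurs and no obtuse angle does. The patches realizing $\alpha_m(\Omega)$ have Lipschitz velocity and finitely many boundary curves, which are analytic except at the center of rotation. This answers a question of Elgindi and Jeong. The proof rests on a Liouville theorem for an unstable two-phase free boundary problem, which lets us insert a corner into a regular flow, and on a lamination of the vorticity along streamlines.
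\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The vorticity $\omega$ of a planar ideal fluid obeys
\begin{equation}\label{euler}
\partial_t\omega+v\cdot\nabla\omega=0,\qquad v=\nabla^\perp\Delta^{-1}\omega .
\end{equation}
By Yudovich's theorem \cite{Y}, the characteristic function $\chi_D$ of a bounded set launches a unique global solution $\chi_{D_t}$, called a vortex patch. When $D_t=e^{i\Omega t}D$ one says that $D$ is a rotating patch, or V-state, with angular velocity $\Omega$.

Discs, annuli and Kirchhoff's ellipses are the explicit examples. Branches of $m$-fold V-states issuing from the disc were computed by Deem and Zabusky \cite{DZ}, constructed in \cite{B,HMV}, and continued globally in \cite{HMW}. Bifurcation from annuli was established in \cite{HHMV}, and its degenerate cases were treated by Hmidi and Mateu \cite{HM} and by Wang, Xu and Zhou \cite{WXZ}. V-states with many holes have been found recently \cite{BCGHM,XZ}. In the other direction, V-states with regular boundary and $\Omega\notin(0,\frac12)$ are radial \cite{GPSY}. We assume throughout that $0<\Omega<\frac12$.

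In computations, branches of V-states typically end at patches with corners. This was observed in \cite{WOZ} for simply connected patches and in \cite{HHMV,HM} for doubly connected ones, and it raises the question of which corners a V-state can have. Overman's formal analysis \cite{O} singled out the right angle. Wang, Zhang and Zhou \cite{WZZ} proved that a V-state which is a Lipschitz domain has no other singularity. Huang, Tong and Zheng \cite{HTZ} have now constructed $m$-fold V-states with right angles for $m\geq12$.

Elgindi and Jeong pointed out a different possibility. They showed that patches made of $m\geq3$ symmetric sectors meeting at the origin keep their corners for all time \cite{EJ2}, and that unbounded unions of straight sectors rotate rigidly \cite{EJ1}. In \cite[Section 5.2]{EJ1} they asked whether these unbounded solutions can be cut off, so as to give \emph{bounded} V-states which are smooth except for a corner at the origin. To our knowledge no bounded V-state in the plane with an acute corner was known. We answer this question positively for every $m\geq3$ and every $\Omega$, and we obtain the complete list of angles smaller than $\pi$.

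Let us fix the terminology. Suppose that, near $z_0$, the boundary $\partial D$ consists of finitely many arcs issuing from $z_0$, of class $C^1$ up to $z_0$ and with distinct tangent half-lines, each of which separates $D$ from its complement. The curvilinear sectors contained in $D$ are then called \emph{corners} of $D$, and their angles at $z_0$ are their \emph{openings}. For $m\geq3$, let $\alpha_m(\Omega)$ be the unique solution $\alpha\in(0,\frac\pi2)$ of
\begin{equation}\label{angle}
\alpha+\arctan\Big(\frac{1-2\Omega}{2\Omega}\tan\alpha\Big)=\frac{2\pi}{m}.
\end{equation}

\begin{mainthm}
Let $\Omega\in(0,\frac12)$.
\begin{enumerate}
\item For every $m\geq3$ there is a bounded $m$-fold symmetric V-state $D$ with angular velocity $\Omega$ and with the following properties. Its boundary has finitely many components and is real analytic away from the origin. Near the origin $\partial D$ consists of $2m$ arcs, of class $C^{1,\nu}$ up to the origin for some $\nu>0$, which bound $m$ corners of opening $\alpha_m(\Omega)$. The velocity is Lipschitz in the whole plane.
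\item There is a bounded V-state with angular velocity $\Omega$ whose boundary is analytic outside a finite set and which has corners of opening $\frac\pi2$.
\item Conversely, if a V-state with angular velocity $\Omega$ has a corner of opening $\alpha<\pi$, at any point, then
$$\alpha\in\Big\{\frac\pi2\Big\}\cup\big\{\alpha_m(\Omega):\ m\geq3\big\}.$$
\end{enumerate}
\end{mainthm}

\begin{remark}
For $m=4$, equation \eqref{angle} reads $\sin^2\alpha=2\Omega$. Hence an angle $\alpha\in(0,\pi)$ is the opening of a corner of some V-state with $0<\Omega<\frac12$ if and only if $\alpha\leq\frac\pi2$. There is no conflict with \cite{WZZ}, because a set made of several sectors with a common vertex is not a Lipschitz domain.
\end{remark}

\begin{remark}
The substance of the theorem is the existence part. Assertion (3) is a short blow-up argument, close to \cite{WZZ} and \cite{EJ2}. The V-states that we construct are not connected, and we have no estimate on the number of their components. We do not prove that a patch consisting of $m$ petals and nothing else can rotate; see \cite[Section 1.4]{EJ2} for a discussion of the numerical evidence. Cusps and openings larger than $\pi$ are not considered.
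\end{remark}

We now describe the proof. After a normalization, the stream function $u$ in the rotating frame satisfies $\Delta u=A$ in $D$ and $\Delta u=-B$ outside, where $B/(A+B)=2\Omega$. Near the corner we want
\begin{equation}\label{twophase}
\Delta u=F_{a,b}(u),\qquad F_{a,b}(s)\triangleq\begin{cases}a,&s<0,\\-b,&s>0,\end{cases}
\end{equation}
with $(a,b)=(A,B)$. This is the unstable two-phase membrane problem, and the rotating sectors are its homogeneous solutions. The difficulty is to join such a solution to a bounded patch.

We first allow $\Delta u$ to take intermediate values. Where $\omega=2\Omega$ the function $u$ is harmonic, and in such a region small patches and small holes behave as point vortices of \emph{opposite} signs. They can therefore form an equilibrium whose stream function is a multiple of $\re z^m$ to leading order at the origin. We then prescribe $\Delta u$ as a function of $u-u(0)$, with a small jump at zero, and find solutions by Schauder's theorem. This way of pinning a level at the origin is due to Andersson and Weiss \cite{AW}.

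A fixed point theorem says nothing about the shape of the singularity. The key observation is that, among $m$-fold homogeneous solutions of \eqref{twophase}, the one with $m$ sectors is extremal for the Weiss energy \cite{W}. Together with a version of the monotonicity formula in which $\re z^m$ is subtracted, in the spirit of Monneau \cite{Mo}, this gives a Liouville theorem. It implies that \emph{every} pinned solution has $m$ corners at the origin. It also shows that this remains true when the jump is slightly increased on a very thin band of streamlines. After finitely many such steps $(a,b)=(A,B)$. The remaining stagnation points are ordinary saddles. We strengthen them by the logarithmic mechanism known for cross singularities \cite{ASW}, until they can carry the full vorticity of a patch. All intermediate values of $\omega$ are then carried by regular streamlines, and we replace them by a fine alternation of $0$ and $1$.

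Section \ref{S2} collects the preliminaries. Section \ref{S3} contains the local analysis at stagnation points, and Section \ref{S4} the global fixed point problem. The Main theorem is proved in Section \ref{S5}.

\medskip
\noindent{\bf Notation.} We write $z=re^{i\theta}$ and $\TT=\RR/2\pi\mathbb Z$. The open disc of center $z$ and radius $r$ is $\DD(z,r)$, and $\DD_r=\DD(0,r)$. The integer $m\geq3$ is fixed. A set or a function is \emph{symmetric} if it is invariant under $z\mapsto e^{2\pi i/m}z$ and $z\mapsto\bar z$.

\section{Preliminaries and background}\label{S2}

\subsection{Boundary equations}\label{S21}
For bounded $g$ with compact support we set
$$\cN g(z)\triangleq\frac1{2\pi}\int_\CC\log\Big|1-\frac z\zeta\Big|\,g(\zeta)\,dA(\zeta),$$
so that $\Delta\cN g=g$ and $\cN g(0)=0$. Let $A,B>0$ satisfy $B/(A+B)=2\Omega$, and put
\begin{equation}\label{stream}
u=(A+B)\cN\chi_D-\frac B4|z|^2 .
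\end{equation}
This is a multiple of the stream function in the rotating frame, so $D$ is a V-state if and only if $\operatorname{div}(\chi_D\nabla^\perp u)=0$. In that case $u$ is constant on every $C^1$ arc separating $D$ from its complement. Conversely, if $\partial D$ is a finite union of $C^1$ arcs and $u$ is constant on each of them, then $D$ is a V-state.

We shall use two classical local facts. Suppose that $\Delta u$ takes two different constant values on the two sides of a $C^{1,\nu}$ arc, $0<\nu<1$.
\begin{itemize}
\item[(F1)] The function $u$ is $C^{2,\nu}$ up to the arc from each side. The local bounds depend only on $\|u\|_\infty$, the two constants and the $C^{1,\nu}$ character of the arc; see \cite{BC,MOV}.
\item[(F2)] If $u$ is constant and $\nabla u\neq0$ on the arc, then the arc is analytic; see \cite[Theorem 3.1$'$]{KNS} and its application in \cite{HMW}.
\end{itemize}

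\subsection{Potential estimates and relaxed solutions}
The next lemma is well known; see \cite{EJ1} for the first part and \cite{ASW} for the second.

\begin{lemma}\label{pot}
There is an absolute constant $C_0\geq1$ with the following properties.
\begin{enumerate}
\item If $g$ is symmetric, then $|\cN g|+r|\nabla\cN g|\leq C_0\|g\|_\infty r^2$.
\item Let $|\Delta v|\leq K$ in $\DD_d$, $v(0)=0$ and $\nabla v(0)=0$. For $0<r\leq d/2$ there is a homogeneous harmonic quadratic polynomial $Q_r$ such that
$$|v-Q_r|+r|\nabla v-\nabla Q_r|\leq C_0\big(K+rd^{-3}\|v\|_\infty\big)r^2\quad\text{on }\partial\DD_r .$$
If $v(\bar z)=v(z)$ one can take $Q_r=S_v(r)\re z^2$, where
$$S_v(r)\triangleq\frac1{4\pi r^2}\int_\TT(r\partial_rv+2v)\cos2\theta\,d\theta .$$
The function $S_v$ is locally Lipschitz and, for almost every $r$,
\begin{equation}\label{Sprime}
4\pi rS_v'(r)=\int_\TT\Delta v(re^{i\theta})\cos2\theta\,d\theta .
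\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $|z|\leq r$. By scaling, the region $|\zeta|<2r$ contributes $O(\|g\|_\infty r^2)$ to $\cN g$ and to $r\nabla\cN g$. For $|\zeta|\geq2r$ we have
$$\log\Big|1-\frac z\zeta\Big|=-\re\Big(\frac z\zeta+\frac{z^2}{2\zeta^2}\Big)+O\big(r^3|\zeta|^{-3}\big),$$
and this expansion may be differentiated. The remainder again contributes $O(\|g\|_\infty r^2)$. If $g$ is symmetric the two explicit terms integrate to zero, since $m\geq3$. This proves (1).

For (2), write $v=\cN(\chi_{\DD_d}\Delta v)+h$ and expand the harmonic function $h$ to second order. On $\overline{\DD_r}$ the function $v$ then differs from a harmonic polynomial of degree at most two by an error of the stated size. The affine part is absorbed in the error because $v$ and $\nabla v$ vanish at $0$. In the even case the quadratic part is a multiple of $\re z^2$, and its coefficient equals $S_v(r)$ up to an admissible error. Identity \eqref{Sprime} is the polar form of $\Delta$ on the mode $\cos2\theta$.
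\end{proof}

Let $F\in L^\infty(\RR)$. We call $u$ a \emph{relaxed solution} of $\Delta u=F(u)$ if $\Delta u\in L^\infty$ and the equation holds almost everywhere on the open set $\{\nabla u\neq0\}$. Since $u\in W^{2,p}_{\rm loc}$ for all $p<\infty$, we have $\Delta u=0$ almost everywhere on $\{\nabla u=0\}$. Thus $|\Delta u|\leq\|F\|_\infty$. In particular, a locally bounded sequence of relaxed solutions with uniformly bounded nonlinearities is precompact in $C^1_{\rm loc}$.

\begin{lemma}\label{closed}
Let $u_n$ be relaxed solutions of $\Delta u_n=F_n(u_n)$. If $u_n\to u$ in $C^1_{\rm loc}$ and $F_n\to F$ weakly-$*$ in $L^\infty(\RR)$, then $u$ is a relaxed solution of $\Delta u=F(u)$.
\end{lemma}

\begin{proof}
Near a point where, say, $\partial_2u\neq0$, use $(x_1,u_n)$ as coordinates. For a test function $\phi$ supported there, $\int F_n(u_n)\phi\,dA=\int F_n(s)k_n(s)\,ds$. The functions $k_n$ are supported in a fixed interval and converge uniformly to the corresponding function for $u$. Hence $\int F_n(u_n)\phi\,dA\to\int F(u)\phi\,dA$.
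\end{proof}

\subsection{Homogeneous solutions}\label{S23}
Fix $a,b>0$ and let $W(s)=a\max(-s,0)+b\max(s,0)$, so that $W'=-F_{a,b}$. We recall the description of the relaxed solutions of \eqref{twophase} of the form $r^2\varphi(\theta)$; compare \cite{ST,WZZ}.

The quantity $\varphi'^2+4\varphi^2+2W(\varphi)$ has zero derivative almost everywhere, so it equals a constant $\kappa^2$. If $\kappa=0$ then $\varphi=0$. If $\kappa>0$, the zeros of $\varphi$ are simple with $|\varphi'|=\kappa$, and $\varphi''+4\varphi=F_{a,b}(\varphi)$. Hence $\varphi$ is alternately negative and positive, on intervals of lengths
$$\alpha(\kappa)=\arctan\frac{2\kappa}a\qquad\text{and}\qquad\beta(\kappa)=\arctan\frac{2\kappa}b .$$
If $s$ is the angle measured from the midpoint of the interval, then respectively
\begin{equation}\label{explicit}
\varphi=\frac a4\Big(1-\frac{\cos2s}{\cos\alpha}\Big)\qquad\text{and}\qquad\varphi=\frac b4\Big(\frac{\cos2s}{\cos\beta}-1\Big).
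\end{equation}
Periodicity means that $\alpha+\beta=2\pi/n$ for an integer $n\geq3$. This determines $\kappa=\kappa_n$, which decreases with $n$. The solution is symmetric if and only if $m$ divides $n$ and $\theta=0$ is one of the midpoints.

We denote by
$$P_{a,b}=r^2\varphi_{a,b}(\theta)$$
the symmetric solution with $n=m$ and $\varphi_{a,b}(0)<0$. It satisfies $|\nabla P_{a,b}|\geq cr$ with $c>0$. The set $\{P_{A,B}<0\}$ consists of $m$ sectors of opening $\alpha_m(\Omega)$. By \eqref{explicit}, every other symmetric homogeneous solution satisfies
\begin{equation}\label{gap}
\varphi(0)-\varphi_{a,b}(0)\geq d_{a,b}\triangleq\frac a4\Big(\frac1{\cos\alpha(\kappa_m)}-\frac1{\cos\alpha(\kappa_{2m})}\Big)>0 .
\end{equation}

\begin{lemma}\label{extremal}
Among symmetric homogeneous solutions, $\varphi_{a,b}$ maximizes
$$E(\varphi)\triangleq\int_\TT\Big(2\varphi^2-\frac12\varphi'^2+W(\varphi)\Big)d\theta .$$
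\end{lemma}

\begin{proof}
Multiplying the equation by $\varphi$ gives $E(\varphi)=\frac12\int W(\varphi)$, which is positive unless $\varphi=0$. By \eqref{explicit},
$$E(\varphi)=\frac\pi4\,\frac{N(\kappa_n)}{(\alpha+\beta)(\kappa_n)},\qquad N\triangleq a^2(\tan\alpha-\alpha)+b^2(\tan\beta-\beta).$$
We have $N'=4\kappa^2(\alpha+\beta)'$, and hence $N<4\kappa^2(\alpha+\beta)$. Therefore $N/(\alpha+\beta)$ increases with $\kappa$. The largest admissible value of $\kappa$ is $\kappa_m$.
\end{proof}

\section{Local structure at the stagnation points}\label{S3}

\subsection{A Liouville theorem}
We use the variable $t=\log r$ and the operator $\mathcal L=\partial_t^2+4\partial_t+4+\partial_\theta^2$, for which $\Delta(r^2U)=\mathcal LU$.

\begin{proposition}\label{liouville}
Let $h=0$ or $h=-\re z^m$. Let $u$ be a symmetric relaxed solution of \eqref{twophase}, in a disc centered at $0$ or in $\CC$, such that $|u-h|\leq Cr^2$.
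\begin{enumerate}
\item Every limit of $r_n^{-2}u(r_nz)$ with $r_n\to0$ is a symmetric homogeneous solution.
\item If $u$ is defined in $\CC$, $h=0$, and $|u-P_{a,b}|\leq\frac12d_{a,b}\,r^2$ for $r\geq1$, then $u=P_{a,b}$.
\item If $u$ is defined in $\CC$, $h=-\re z^m$, and $a=b=1$, then $u=P_{1,1}-\re z^m$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $u=r^2U$, $h=r^2H$, $V=U-H$ and $g=\Delta u$. Then $\mathcal LV=g$, $-b\leq g\leq a$ and $H_t=(m-2)H$. Since $V$ is bounded, it is uniformly bounded in $W^{2,p}$ on cylinders $[t,t+1]\times\TT$ which stay away from the boundary of the domain. The function
$$\cE(t)\triangleq\int_\TT\Big(\frac12V_t^2+2V^2-\frac12V_\theta^2+W(U)-W(H)\Big)d\theta$$
is thus locally absolutely continuous. It is bounded there because $W$ is Lipschitz. The equation gives
$$\cE'=-4\int_\TT V_t^2+\int_\TT\big(gU_t+\partial_tW(U)\big)-(m-2)\int_\TT\big(gH+W(H)\big).$$
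The second integrand vanishes almost everywhere on $\{\nabla u\neq0\}$. On $\{\nabla u=0\}$ we have $g=0$ almost everywhere and $U_t=-2U$, so it equals $-2W(U)\leq0$. The third integrand is nonnegative because $-b\leq g\leq a$. Hence
\begin{equation}\label{mono}
\cE'(t)\leq-4\int_\TT V_t^2\,d\theta .
\end{equation}
It follows that $\cE$ has a limit at each infinite end of the cylinder, and that $V_t$ is square integrable there. Every sequence of translates of $V$ going to such an end has a subsequence converging in $C^1_{\rm loc}$ to a function of $\theta$ alone.

As $t\to-\infty$ we have $H\to0$, and Lemma \ref{closed} gives (1). By Lemma \ref{extremal},
\begin{equation}\label{left}
\cE(-\infty)\leq E(\varphi_{a,b}).
\end{equation}

Now let $\varphi$ be a limit of translates of $V$ as $t\to+\infty$. In case (2), $r^2\varphi$ is a homogeneous solution, and $\varphi=\varphi_{a,b}$ by \eqref{gap}. In case (3) the term $h$ dominates at infinity, so $\nabla u\neq0$ for large $r$ and $g\to\sgn\cos m\theta$ almost everywhere. Thus $\varphi''+4\varphi=\sgn\cos m\theta$. The function $\varphi_{1,1}$ solves the same equation, and the $2\pi/m$-periodic solution is unique since $m\geq3$. So $\varphi=\varphi_{1,1}$, and
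$$W(U)-W(H)=|H+V|-|H|\longrightarrow-\varphi_{1,1}\sgn\cos m\theta=W(\varphi_{1,1})$$
boundedly and almost everywhere.

In both cases $\cE(+\infty)=E(\varphi_{a,b})$. By \eqref{mono} and \eqref{left}, $\cE$ is constant and $V_t=0$. Hence $V=\varphi_{a,b}$.
\end{proof}

\subsection{Stability of the corner}
We now show that a solution which vanishes at the origin and is close to $P_{a,b}$ at one scale stays close to it at all smaller scales.

\begin{proposition}\label{stable}
For every compact set $\mathcal Q\subset(0,\infty)^2$ there is $\delta>0$ with the following property. Let $(a,b),(a',b')\in\mathcal Q$. Suppose that $\|F-F_{a,b}\|_\infty\leq\delta$ and that $F=F_{a',b'}$ in some neighborhood of $0$. Let $u$ be a symmetric relaxed solution of $\Delta u=F(u)$ in $\DD_1$ with
$$u(0)=0,\qquad\|u-P_{a,b}\|_{L^\infty(\DD_1)}\leq\delta .$$
Then $\nabla u\neq0$ for $0<r\leq\frac12$, and $r^{-2}u(r\,\cdot)\to P_{a',b'}$ in $C^1_{\rm loc}$ as $r\to0$.
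\end{proposition}

\begin{proof}
The function $u-\cN(\chi_{\DD_1}\Delta u)$ is harmonic, bounded, symmetric and zero at the origin. By Lemma \ref{pot}(1), $|u|\leq Cr^2$, with $C$ depending only on $\mathcal Q$ and $m$ when $\delta\leq1$. Fix $0<\varepsilon<\frac12\min_{\mathcal Q}d_{a,b}$. We claim that, for $\delta$ small,
\begin{equation}\label{allscales}
|u-P_{a,b}|\leq\varepsilon r^2\quad\text{in }\DD_1 .
\end{equation}
Otherwise take counterexamples $u_n$ with $\delta_n\to0$ and $(a_n,b_n)\to(a,b)$. Let $r_n$ be the largest radius such that $\max_{\partial\DD_{r_n}}|u_n-P_{a_n,b_n}|=\varepsilon r_n^2$. Then $0<r_n^2\leq\delta_n/\varepsilon\to0$. A subsequence of $r_n^{-2}u_n(r_nz)$ converges to an entire relaxed solution $u_\infty$ of \eqref{twophase} with $|u_\infty|\leq Cr^2$. It satisfies $|u_\infty-P_{a,b}|\leq\varepsilon r^2$ for $r\geq1$, with equality at a point of the unit circle. This contradicts Proposition \ref{liouville}(2).

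Since $\Delta(u-P_{a,b})$ is bounded, \eqref{allscales} and the gradient estimate on discs of radius $\sqrt\varepsilon\,r$ give $|\nabla u-\nabla P_{a,b}|\leq C\sqrt\varepsilon\,r$ for $r\leq\frac12$. If $\varepsilon$ was chosen small enough, $\nabla u\neq0$ for $0<r\leq\frac12$.

Near the origin $u$ solves \eqref{twophase} with the constants $a',b'$, so its blow-up limits are homogeneous by Proposition \ref{liouville}(1). For $\delta$ small they lie within $2\varepsilon r^2$ of $P_{a',b'}$. By \eqref{gap} they are equal to $P_{a',b'}$.
\end{proof}

\begin{proposition}\label{holder}
Let $u$ be a symmetric relaxed solution of \eqref{twophase} near $0$ such that $r^{-2}u(r\,\cdot)\to P_{a,b}$ in $C^1_{\rm loc}$. Then, near $0$, the gradient of $u$ is Lipschitz and $\{u=0\}$ consists of $2m$ arcs. They are of class $C^{1,\nu}$ up to the origin, for some $\nu>0$, and are tangent to the zero rays of $P_{a,b}$.
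\end{proposition}

\begin{proof}
Write $\varphi=\varphi_{a,b}$, $u=r^2U$ and $Z=U-\varphi$, and let $\theta_j$ be the zeros of $\varphi$. For very negative $t$ we have $\nabla u\neq0$, and the zero set of $U$ consists of graphs $\theta=\theta_j+\phi_j(t)$, where
\begin{equation}\label{graphs}
\phi_j(t)=-(1+o(1))\,Z\big(t,\theta_j+\phi_j(t)\big)/\varphi'(\theta_j).
\end{equation}
These graphs are uniformly $C^{1,1/2}$. Applying (F1) on rescaled dyadic annuli shows that $\nabla^2u$ is bounded.

Let $\mathfrak m(T)=\sup_{t\leq T}|Z|$. We claim that, for some $\ell>0$, we have $\mathfrak m(T-\ell)\leq\frac12\mathfrak m(T)$ for all $T\leq-\ell$. If not, there are $T_n\leq-n$ and $t_n\leq T_n-n$ with $\max|Z(t_n,\cdot)|>\frac12\mathfrak m_n$, where $\mathfrak m_n=\mathfrak m(T_n)\to0$. The functions $Z_n=Z(t_n+\cdot,\cdot)/\mathfrak m_n$ are bounded by $1$ for $t\leq n$. Moreover $\mathcal LZ_n$ equals $\pm(a+b)/\mathfrak m_n$ between $\theta_j$ and $\theta_j+\phi_j$, and vanishes elsewhere. Its mass on any disc of radius $s\leq1$ is therefore $O(s)$, which makes the $Z_n$ locally equicontinuous. By \eqref{graphs}, a subsequence converges to a bounded symmetric function $Z_\infty\neq0$ on $\RR\times\TT$ such that
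$$(\partial_t^2+4\partial_t+4)Z_\infty=\mathcal HZ_\infty,\qquad\mathcal H\triangleq-\partial_\theta^2-\frac{a+b}{\kappa_m}\sum_j\delta_{\theta_j}.$$
Expand $Z_\infty$ in the symmetric eigenfunctions of $\mathcal H$. The coefficient corresponding to an eigenvalue $\lambda$ solves $c''+4c'+(4-\lambda)c=0$. This equation has a nonzero bounded solution on $\RR$ only if $\lambda=4$. A symmetric eigenfunction $\xi$ with $\lambda=4$ would be a multiple of $\cos2s$ on each interval, in the notation of \eqref{explicit}. Then $\xi(\theta_j)\neq0$, and the jump of $\xi'$ at $\theta_j$ would be $2(\tan\alpha+\tan\beta)\xi(\theta_j)$. The equation requires the jump $-(a+b)\kappa_m^{-1}\xi(\theta_j)$, which has the opposite sign. This proves the claim.

Thus $Z$ decays exponentially as $t\to-\infty$. By interpolation so do the $C^{1,1/4}$ norms of $Z$ on unit cylinders, and those of $\phi_j$ on unit intervals. This gives the $C^{1,\nu}$ regularity of the arcs.
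\end{proof}

\subsection{Strong saddles}
The next result says that a saddle with a large quadratic part survives the changes of vorticity that we shall make around it.

\begin{proposition}\label{saddle}
Let $0<\sigma\leq K\leq K'$. Let $G$ satisfy $|G|\leq K$ and be of one of the following types:
\begin{itemize}
\item[(I)] $sG(s)\leq-\sigma|s|$ for all $s$;
\item[(II)] for some $\lambda\in(0,\infty]$, $G$ is constant on $(-\lambda,\lambda)$ and $G(s)=-\sigma\sgn s$ elsewhere.
\end{itemize}
Let $v$ be a relaxed solution of $\Delta v=G(v)$ near $\overline{\DD_\varrho}$, with $v(\bar z)=v(z)$, $v(0)=0$ and $\nabla v(0)=0$. Put $S=S_v$. Assume that $S(\varrho)\geq40KK'/\sigma$ and that
\begin{equation}\label{approx}
|v-S(r)\re z^2|+r|\nabla v-S(r)\nabla\re z^2|\leq K'r^2\quad\text{for }0<r\leq\varrho .
\end{equation}
Then $S\geq\frac12S(\varrho)$ on $(0,\varrho]$, and $0$ is the only critical point of $v$ in $\overline{\DD_\varrho}$. For type {\rm(I)}, $S(r)\to\infty$ as $r\to0$, and $\{v=0\}$ consists near $0$ of four arcs, $C^1$ up to $0$ and tangent to the diagonals.
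\end{proposition}

\begin{proof}
Put $\epsilon=\sigma/(20K)$, so that $S(\varrho)\geq2K'/\epsilon$. Call a radius \emph{good} if $S(r)\geq K'/\epsilon$. On a circle of good radius $\nabla v\neq0$ and
$$\Big|\frac v{S(r)r^2}-\cos2\theta\Big|\leq\epsilon .$$
In particular $v$ has the sign of $\cos2\theta$ wherever $|\cos2\theta|>\epsilon$.

For type (I), identity \eqref{Sprime} gives, at almost every good radius,
\begin{equation}\label{growth}
-4\pi rS'\geq\sigma(4-2\pi\epsilon)-2\pi K\epsilon\geq2\sigma .
\end{equation}
By continuity all radii are good, and $S$ increases to infinity as $r$ decreases to $0$. The description of the zero set follows from \eqref{approx}.

For type (II), let $r_1\in(0,\varrho]$ be the largest radius with $\epsilon S(r_1)r_1^2\leq\lambda$. It exists because $|rS'|\leq K$ by \eqref{Sprime}, so that $r^2S\to0$. On a circle of good radius $r>r_1$, the inequality $|v|<\lambda$ implies $|\cos2\theta|\leq2\epsilon$. Comparing $G$ with $-\sigma\sgn$ and arguing as in \eqref{growth}, we get $-4\pi rS'\geq2\sigma-8\pi K\epsilon>0$. Hence $S\geq S(\varrho)$ on $[r_1,\varrho]$.

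On $[\epsilon r_1,r_1]$ we have $S\geq S(\varrho)-K\log\frac1\epsilon>\frac12S(\varrho)$, so these radii are good as well. For $r\leq\epsilon r_1$, since $K\leq K'\leq S(r_1)$ and $\epsilon\leq\frac1{20}$,
$$|v|\leq S(r_1)r^2\Big(2+\log\frac{r_1}r\Big)\leq S(r_1)r_1^2\,\epsilon^2\Big(2+\log\frac1\epsilon\Big)<\lambda .$$
So $\Delta v$ is constant on almost every circle of good radius $r\leq\epsilon r_1$, and $S'=0$ there. By continuity $S$ is constant on $(0,\epsilon r_1]$, and all radii are good.
\end{proof}

\section{The global problem}\label{S4}

\subsection{An equilibrium of point vortices}
For $\bp=(q,p)\in(0,\infty)^2$ let
$$u_\bp(z)\triangleq q\log|1-z^m/p|-\log|1+z^m| .$$
Its singularities, which we call the vortices, are the $m$ rotations of $z_1=p^{1/m}$ and of $z_2=e^{i\pi/m}$. Their strengths are $\gamma_1=q$ and $\gamma_2=-1$. The gradient of $u_\bp-\gamma_j\log|z-z_j|$ at $z_j$ equals $f_j(\bp)\,z_j/|z_j|$, where
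$$f_1=p^{-1/m}\Big(\frac{(m-1)q}2-\frac{mp}{1+p}\Big),\qquad f_2=\frac{mq}{1+p}-\frac{m-1}2 .$$
The map $f=(f_1,f_2)$ vanishes at $\bp_0=(q_0,q_0^2)$, where
$$q_0+\frac1{q_0}=\frac{2m}{m-1},\qquad1<q_0\leq\frac{3+\sqrt5}2 .$$
Its Jacobian matrix $J$ at $\bp_0$ has determinant $q_0^{-2/m}m^2(1-q_0^2)(1+q_0^2)^{-3}\neq0$.

The function $u_0\triangleq u_{\bp_0}$ satisfies
$$2\partial_zu_0=mz^{m-1}\,\frac{(q_0-1)z^m+q_0(q_0+1)}{(z^m-q_0^2)(z^m+1)} .$$
Its critical points are therefore the origin, where
\begin{equation}\label{monkey}
u_0=-(1+q_0^{-1})\re z^m+O(r^{2m}),
\end{equation}
and the $m$ rotations of the nondegenerate saddle $z_*=\big(\frac{q_0(q_0+1)}{q_0-1}\big)^{1/m}e^{i\pi/m}$. On the half-line $\{re^{i\pi/m}:r>1\}$ the function $u_0$ tends to $+\infty$ at both ends. Hence
$$u_0(z_*+e^{i\pi/m}z)=c_*+S_*\re z^2+O(|z|^3),\qquad S_*>0 .$$
The critical value is
$$c_*=(q_0-1)\log\frac{q_0^2+1}{q_0-1}-q_0\log q_0>0 .$$
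Indeed $\frac{q^2+1}{q-1}\geq2+2\sqrt2>4.8$ for all $q>1$, whereas the increasing function $q^{q/(q-1)}$ is smaller than $4.8$ at $q=\frac{3+\sqrt5}2$.

\subsection{Lyapunov--Schmidt reduction}
We replace the vortices by small cores, and cut off the nearly rigidly rotating background at a large radius. Desingularizations of this kind are standard \cite{HM2,HW}. We need one that tolerates perturbations which are small only in $C^1$.

Let $X$ be the Banach space of symmetric $C^1$ functions $e$ with $e(0)=0$ and
$$\|e\|\triangleq\sup_{\CC}(1+|z|)|\nabla e(z)|<\infty .$$
Suppose that symmetric functions $g_n$, supported in a fixed disc, converge weakly-$*$ in $L^\infty$ to $g$. Then
\begin{equation}\label{compact}
\cN g_n\to\cN g\quad\text{in }X .
\end{equation}
This follows from the Arzel\`a--Ascoli theorem on a larger disc, and outside it from the maximum principle for the bounded holomorphic functions $z\,\partial_z\cN(g_n-g)$.

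Let $0<\sigma\leq1$, and let $A,B,R$ be large. For small $\eta\in C(\TT)$ put $K(\eta)=\{se^{i\theta}:0\leq s<1+\eta(\theta)\}$. Define $\rho_1,\rho_2$ by $(A-\sigma)\rho_1^2=2q$ and $(B+\sigma)\rho_2^2=2$, and set
$$K_0=R\,K(\eta_0),\qquad K_j=z_j+\rho_j\frac{z_j}{|z_j|}K(\eta_j),\quad j=1,2 .$$
Here $\eta_0$ is even, $2\pi/m$-periodic and of mean zero, while $\eta_1,\eta_2$ are even and orthogonal to $1$ and $\cos\theta$. We parametrize $\partial K_j$ by the angle $\theta$ in $K(\eta_j)$. Let $\mathcal K_j$ be the union of the $m$ rotations of $K_j$, and let $M=K_0\setminus\overline{\mathcal K_1\cup\mathcal K_2}$. For $e\in X$ define
\begin{equation}\label{ansatz}
u=(A-\sigma)\cN\chi_{\mathcal K_1}-(B+\sigma)\cN\chi_{\mathcal K_2}+\Big[(B+\sigma)\cN\chi_{K_0}-\frac B4|z|^2\Big]+e .
\end{equation}
This function is symmetric and $u(0)=0$. Moreover $\Delta(u-e)$ equals $A$ in $\mathcal K_1$, $\sigma$ in $M$, and $-B$ elsewhere. Fix a small closed disc $\mathcal U$ centered at $\bp_0$ on which $q>1$.

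\begin{lemma}\label{reduction}
Given $\sigma$, let $A$ and $B$ be large enough, with $B/\sigma\notin\mathbb Z$, and then let $R$ be large enough. For $\bp\in\mathcal U$ and $\|e\|\leq1$ there are $\eta_0,\eta_1,\eta_2$ and $\ell=(\ell_1,\ell_2)\in\RR^2$, depending continuously on $(\bp,e)$, such that $u$ is constant on $\partial K_0$ and $u-\rho_j\ell_j\cos\theta$ is constant on $\partial K_j$, $j=1,2$. In addition,
\begin{gather}
|\ell-f(\bp)|\leq C(\|e\|+\sigma),\label{force}\\
\Big|\nabla u-\nabla u_\bp-\frac\sigma2z-\nabla e\Big|\leq\sigma^2\Big(1+\frac1{d(z)}\Big)\quad\text{in }\overline M,\label{grad}
\end{gather}
where $C$ depends only on $m$, and $d(z)$ is the distance to the vortices.
\end{lemma}

\begin{proof}
Let $\psi_\eta=\frac1{2\pi}\log|\cdot|*\chi_{K(\eta)}$, $x_\eta(\theta)=(1+\eta(\theta))e^{i\theta}$ and $\cA(\eta)=\psi_\eta\circ x_\eta$. Then $\cA(0)=0$ and
$$\cA'(\eta)\xi=(\partial_r\psi_\eta\circ x_\eta)\,\xi+\frac1{2\pi}\int_\TT\log|x_\eta(\cdot)-x_\eta(s)|\,(1+\eta(s))\,\xi(s)\,ds .$$
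For $\|\eta\|_\infty\leq\frac12$ we have $|x_\eta(\theta)-x_\eta(s)|\geq\frac12|e^{i\theta}-e^{is}|$. The kernels are thus uniformly integrable, and $\cA$ is of class $C^1$ near $0$ in $C(\TT)$. The operator $\cA'(0)-\frac12\mathrm{Id}$ is compact, and $\cA'(0)\cos k\theta=\frac12(1-\frac1k)\cos k\theta$ for $k\geq1$.

The equations to be solved are
\begin{align*}
2\gamma_j\cA(\eta_j)+w_j|_{\partial K_j}&=0\quad\text{modulo }1\text{ and }\cos\theta,\qquad j=1,2,\\
(B+\sigma)\cA(\eta_0)-\tfrac B4(1+\eta_0)^2+R^{-2}w_0|_{\partial K_0}&=0\quad\text{modulo constants.}
\end{align*}
Here $w_j$ is $u$ without the potential of the core $K_j$, and $w_0$ is $u$ without the bracket in \eqref{ansatz}. If we drop the terms $w_j$ and $w_0$, the linearizations at zero have the multipliers $\gamma_j(1-\frac1k)$, $k\geq2$, and $\frac12\big(\sigma-\frac{B+\sigma}k\big)$, $k\in m\mathbb N^*$. None of them vanishes, so these operators are invertible by the Fredholm alternative.

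We work in the set where $\|\eta_j\|_\infty\leq C\rho_j$ for $j=1,2$ and $\|\eta_0\|_\infty\leq C'R^{-2}$. The constant $C$ depends only on $m$, while $C'$ may depend on $\sigma$ and $B$. The set $K_0$ differs from $\DD_R$ within an annulus of width $O(R^{-1})$. Therefore the gradient of the bracket in \eqref{ansatz} is $\frac\sigma2z+O(R^{-1}\log R)$ on $\overline{K_0}$. Outside $K_j$, the gradient of the potential of that core differs from $\gamma_j\nabla\log|z-z_j|$ by $o(1)/|z-z_j|$ as $\rho_j\to0$. This gives \eqref{grad}, and also
\begin{equation}\label{wj}
\Big|\nabla w_j-f_j(\bp)\frac{z_j}{|z_j|}\Big|\leq C(\|e\|+\sigma)\quad\text{in }\DD(z_j,2\rho_j).
\end{equation}

Modulo constants, $w_j|_{\partial K_j}$ is $O(\rho_j)$, and so is its Lipschitz constant with respect to $(\eta_0,\eta_1,\eta_2)$. For the dependence on $\eta_0$ we use the symmetry: on bounded sets a variation $\xi$ of $\eta_0$ changes the gradient of the bracket by $O(BR^{2-m}\|\xi\|_\infty)$. Since $|\nabla w_0|\leq C/|z|$ at large distance, $R^{-2}w_0|_{\partial K_0}$ and its Lipschitz constant are $O(R^{-2})$ modulo constants. The contraction principle now gives a solution depending continuously on $(\bp,e)$.

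Finally, $\cA(\eta_j)=\cA'(0)\eta_j+o(\rho_j)$, and $\cA'(0)\eta_j$ is orthogonal to $\cos\theta$. Thus \eqref{force} follows from \eqref{wj}.
\end{proof}

Parameters $(A,B,R)$ as in Lemma \ref{reduction} will be called \emph{admissible}. We now fix some constants which depend only on $m$.

Choose $L\geq|z_*|+4$ such that, for $r\geq L$ and $\bp\in\mathcal U$, we have $d(z)\geq1$, $u_0>c_*+2$, and $r\partial_ru_\bp$ is bounded below by a positive constant. Choose $r_0\leq1$ such that the closed discs $\overline{\DD_{2r_0}}$ and $\overline{\DD(z_*,2r_0)}$ contain no vortex of $u_0$ and only one critical point each, and such that $u_0$ oscillates by less than $\frac14\min(c_*,1)$ on each of them. Let $I$ be the closed diameter of $\DD(z_*,r_0)$ lying on the ray $\theta=\pi/m$, and put
$$c=c(u)\triangleq\min_Iu .$$
Let
$$\mathcal B=\big\{(\bp,e):\ |\bp-\bp_0|\leq C_1\tau,\ \|e\|\leq\tau\big\}.$$
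We take $C_1$ large and then $\tau$ small. By \eqref{force} and \eqref{grad}, the following properties then hold on $\mathcal B$, for all $\sigma\leq\tau$ and all admissible parameters.
\begin{itemize}
\item[(P1)] $|\bp-J^{-1}\ell-\bp_0|\leq C_1\tau$. If $\ell=0$, then $|\bp-\bp_0|\leq C(\|e\|+\sigma)$.
\item[(P2)] In $\overline M\cap\{r\geq L\}$ we have $\partial_ru>0$ and $u>c+1$. Every critical point of $u$ in $\overline M$ lies in $\DD_{r_0}$ or in a rotation of $\DD(z_*,r_0)$.
\item[(P3)] The discs $\DD_{2r_0}$ and $\DD(z_*,2r_0)$ lie in $M$. On the first one $u<c_*/2$. On the second one $u>c_*/2$ and $|u-c|<1$.
\item[(P4)] Every point $y\in I$ with $u(y)=c$ is interior to $I$.
\end{itemize}
By reflection symmetry, a point $y$ as in (P4) is a critical point of $u$. We associate with it the function
\begin{equation}\label{vdef}
v(z)\triangleq u(y+e^{i\pi/m}z)-c,\qquad z\in\DD_{r_0}.
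\end{equation}
It satisfies $v(\bar z)=v(z)$, $v(0)=0$ and $\nabla v(0)=0$.

\subsection{Prescribing the vorticity}
A \emph{profile} is a pair $(F,G)$ of measurable functions from $\RR$ to $[-B,A]$. It determines the nonlinearities
$$\Phi_c(s)\triangleq\begin{cases}F(s),&s<c_*/2,\\G(s-c),&s\geq c_*/2 .\end{cases}$$
Thus $F$ is pinned at the level of the origin, and $G$ at the level of the saddles. A \emph{solution} for the profile is a triple $(\bp,e,\mu)\in\mathcal B\times[0,1]$ such that
\begin{itemize}
\item $\ell=0$, and $e=\cN g$ for a bounded function $g$ vanishing outside $M$;
\item $u$ is a relaxed solution of $\Delta u=\sigma+\mu\,(\Phi_c(u)-\sigma)$ in $M$, with $c=c(u)$;
\item $\mu=1$ or $\|e\|=\tau$.
\end{itemize}
The number $\mu$ comes from a truncation, which will turn out to be inactive.

\begin{proposition}\label{exist}
Fix $\sigma\leq\tau$ and admissible parameters. Every profile has a solution. If $(F_n,G_n)\to(F,G)$ weakly-$*$, then every sequence of solutions for $(F_n,G_n)$ has a subsequence converging to a solution for $(F,G)$. Along it, $u_n\to u$ in $C^1_{\rm loc}(\CC)$.
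\end{proposition}

\begin{proof}
We begin with the compactness. The functions $g_n$ are uniformly bounded and supported in $\DD_{2R}$. By \eqref{compact}, a subsequence of $(\bp_n,e_n,\mu_n)$ converges. The contours converge by Lemma \ref{reduction}, so $u_n\to u$ in $C^1_{\rm loc}$ and $c_n\to c$. The nonlinearities converge weakly-$*$, and Lemma \ref{closed} shows that the limit is a solution.

For the existence, let $\Phi^k_c$ be the mollification of $\Phi_c$ at scale $1/k$. It is jointly continuous in $(s,c)$. Let $\Pi$ be the radial retraction of $X$ onto $\{\|e\|\leq\tau\}$. By (P1) and \eqref{compact},
$$(\bp,e)\longmapsto\Big(\bp-J^{-1}\ell,\ \Pi\,\cN\big[(\Phi^k_{c(u)}(u)-\sigma)\chi_M\big]\Big)$$
is a continuous compact map of $\mathcal B$ into itself. Schauder's theorem gives a fixed point, which is a solution with $\Phi^k_c$ in place of $\Phi_c$. We let $k\to\infty$ and argue as in the first paragraph.
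\end{proof}

\section{Proof of the Main theorem}\label{S5}

We say that a profile is \emph{regular of class} $(a,b,k)$ if \emph{each} of its solutions has the following properties.
\begin{itemize}
\item[(R1)] $\|e\|<\tau$, and hence $\mu=1$.
\item[(R2)] The only critical points of $u$ in $\overline M$ are $0$ and the $m$ rotations of a single point $y\in I$.
\item[(R3)] $r^{-2}u(r\,\cdot)\to P_{a,b}$ in $C^1_{\rm loc}$ as $r\to0$.
\item[(R4)] The function $v$ in \eqref{vdef} satisfies $\liminf_{r\to0}S_v(r)>k$.
\end{itemize}
Our aim is to find a regular profile which takes only the values $A$ and $-B$.

\subsection{The initial profile}
Let $F_0=-\sigma\sgn$, and let $G_0$ equal $-\sigma$ on $(0,1)$ and $\sigma$ elsewhere.

\begin{lemma}\label{initial}
If $\sigma$ is small enough, then $(F_0,G_0)$ is regular of class $(\sigma,\sigma,k)$ for all admissible parameters and all $k$.
\end{lemma}

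\begin{proof}
Take any sequence $\sigma\to0$, with admissible parameters and solutions; we omit the index. It suffices to prove that, along a subsequence, (R1)--(R3) eventually hold and $S_v(r)\to\infty$ as $r\to0$.

By (P2), $g$ vanishes outside $\DD_L$, and clearly $|g|\leq2\sigma$. Hence $\|e\|\leq C\sigma$, which gives (R1). By (P1) and \eqref{grad}, $u\to u_0$ in $C^1$ on the two discs of (P3). In particular $y\to z_*$, and it is enough to study $u$ in fixed small neighborhoods of $z_*$ and of $0$.

\emph{The saddle.} By (P3), $v$ is a relaxed solution of $\Delta v=-\sigma\sgn v$. By Lemma \ref{pot}(2) there is a fixed small $\varrho$ such that \eqref{approx} eventually holds with $K'=S_*/100$. Moreover $S_v(\varrho)\to S_*$, because $u_0$ is harmonic near $z_*$. Proposition \ref{saddle} applies with $K=\sigma$. It shows that $y$ is the only critical point in $\DD(y,\varrho)$, and that $S_v(r)\to\infty$.

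\emph{The origin.} In $\DD_{r_0}$ the function $u$ is a relaxed solution of $\Delta u=-\sigma\sgn u$. The symmetric harmonic function $u-\cN(\chi_{\DD_{r_0}}\Delta u)$ converges to $u_0$. By \eqref{monkey} and Lemma \ref{pot}(1) there are numbers $\gamma\to1+q_0^{-1}$ such that
\begin{equation}\label{inner}
|u+\gamma\re z^m|+r|\nabla(u+\gamma\re z^m)|\leq C(\sigma r^2+r^{2m})\quad\text{for }r\leq r_0/2 .
\end{equation}
Put $\rho=(\sigma/\gamma)^{1/(m-2)}$. Then $\nabla u\neq0$ for $T\rho\leq r\leq1/T$, where $T$ is a large fixed number.

By \eqref{inner} and Proposition \ref{liouville}(3), a subsequence of $\widetilde u(z)=u(\rho z)/(\sigma\rho^2)$ converges in $C^1_{\rm loc}$ to $P_{1,1}-\re z^m$. The two terms of this limit have the same sign everywhere. Its radial derivative therefore vanishes only on their common zero rays, where its angular derivative is nonzero. So the limit has no critical point other than $0$.

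Let $\delta$ be given by Proposition \ref{stable} for $\mathcal Q=\{(1,1)\}$, and fix $s>0$ with $s^{m-2}<\delta$. Eventually that proposition applies to $s^{-2}\widetilde u(s\,\cdot)$. It gives (R3), since $\sigma P_{1,1}=P_{\sigma,\sigma}$, and it excludes critical points of $\widetilde u$ in $0<r\leq s/2$. The $C^1$ convergence excludes them in $s/2\leq r\leq T$. This completes the proof of (R2).
\end{proof}

From now on we fix such a $\sigma$, and admissible parameters with $B/(A+B)=2\Omega$. Let $\mathcal Q$ be the segment joining $(\sigma,\sigma)$ to $(A,B)$, and let $\delta$ be given by Proposition \ref{stable}. Put
$$K=\max(A,B),\qquad K'=2C_0K,\qquad\Lambda=40KK'/\sigma .$$

\subsection{Changing the profile}

\begin{lemma}\label{persist}
Let $(F,G)$ be regular of class $(a,b,k)$, with $(a,b)\in\mathcal Q$ and $k\geq\Lambda$. Let $(a',b')\in\mathcal Q$, and let $(F_n,G_n)$ be profiles converging weakly-$*$ to $(F,G)$. Suppose that, on an interval $(-s_0,s_0)$ independent of $n$,
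\begin{itemize}
\item $|F_n-F_{a,b}|\leq\delta$, and $F_n=F_{a',b'}$ in a neighborhood of $0$ which may depend on $n$;
\item $G_n$ coincides with a function of type {\rm(I)} or {\rm(II)}.
\end{itemize}
Then, for large $n$, the profile $(F_n,G_n)$ is regular of class $(a',b',k/2)$. If the type is always {\rm(I)}, it is regular of class $(a',b',k)$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence of solutions violating the conclusion. By Proposition \ref{exist} we may assume that it converges to a solution for $(F,G)$, which satisfies (R1)--(R4). Then (R1) holds for large $n$. By (P2), the critical points of $u_n$ in $\overline{M_n}$ can accumulate only at $0$ and at the rotations of $y$. In particular $y_n\to y$ for any choice of minimum points $y_n\in I$.

By (R3), choose $r\leq r_0$ such that $|u|<s_0$ on $\overline{\DD_r}$ and $\|r^{-2}u(r\,\cdot)-P_{a,b}\|_{L^\infty(\DD_1)}<\delta$. The same inequalities hold for $u_n$ when $n$ is large. Proposition \ref{stable} shows that $u_n$ has no critical point in $\DD_{r/2}\setminus\{0\}$, and that it satisfies (R3) with $(a',b')$.

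By (R4) and Lemma \ref{pot}(2), choose $\varrho$ so small that $S_v(\varrho)>k$, that $|v|<s_0$ on $\overline{\DD_\varrho}$, and that all the $v_n$ satisfy \eqref{approx}. For large $n$ we have $S_{v_n}(\varrho)>k\geq\Lambda$ and $|v_n|<s_0$ on $\overline{\DD_\varrho}$. Proposition \ref{saddle} shows that $y_n$ is the only critical point of $u_n$ in $\DD(y_n,\varrho)$. It also gives $\liminf_{r\to0}S_{v_n}(r)>k/2$, the limit being infinite for type (I). So these solutions satisfy the conclusion after all.
\end{proof}

\subsection{Proof of assertions (1) and (2)}
We start from $(F_0,G_0)$, which is regular of class $(\sigma,\sigma,2\Lambda)$, and apply Lemma \ref{persist} finitely many times.

\emph{Step 1: raising the jump at the origin.} Divide $\mathcal Q$ into finitely many steps of length at most $\delta$. Suppose that $(F,G_0)$ is regular of class $(a,b,2\Lambda)$ and that $F=F_{a,b}$ near $0$. Let $(a',b')$ be the next point of the subdivision. Define $F_n$ to be $F_{a',b'}$ on $(-\frac1n,\frac1n)$ and $F$ elsewhere. For large $n$, the profile $(F_n,G_0)$ is regular of class $(a',b',2\Lambda)$. At the end we obtain a profile $(F,G_0)$, regular of class $(A,B,2\Lambda)$, with $F=F_{A,B}$ near $0$.

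\emph{Step 2: the saddles.} Put $G_*\equiv A$ for assertion (1), and $G_*=F_{A,B}$ for assertion (2). Define $G_n$ to be $G_*$ on $(-\frac1n,\frac1n)$ and $G_0$ elsewhere. On $(-1,1)$ it coincides with a function of type (II) in the first case, and of type (I) in the second. We obtain a profile $(F,G)$ with $G=G_*$ near $0$. It is regular of class $(A,B,\Lambda)$ in the first case and $(A,B,2\Lambda)$ in the second.

\emph{Step 3: lamination.} On each interval $(\frac jn,\frac{j+1}n)$, $j\in\mathbb Z$, replace $F$ by the function with the same mean which equals $A$ on an initial subinterval and $-B$ on the rest. Do the same with $G$. The new profiles converge weakly-$*$ to $(F,G)$. For large $n$ they coincide with $(F_{A,B},G_*)$ on a fixed neighborhood of $0$. By Lemma \ref{persist} they are regular for large $n$. Fix such an $n$, and take a solution given by Proposition \ref{exist}.

\emph{Step 4: the patch.} We have $\mu=1$, and the critical set of $u$ in $\overline M$ is finite. Hence $\Delta u=\Phi_c(u)$ almost everywhere in $M$. The function $\Phi_c$ takes only the values $A$ and $-B$, and it has finitely many jumps on $u(\overline M)$. Thus $\Delta u\in\{A,-B\}$ almost everywhere in $\CC$. Let $D$ be the set of points near which $\Delta u=A$ almost everywhere. It is open, bounded and symmetric. Since $e=\cN g$, formula \eqref{ansatz} reduces to \eqref{stream}.

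Because $\ell=0$, the function $u$ is constant on each component of $\partial M$, and $\nabla u\neq0$ there. So $\partial D$ is contained in finitely many level sets of $u|_{\overline M}$. Near each noncritical point of $\partial D$, the set $D$ is one side of a level curve. This curve is $C^{1,1/2}$, and hence analytic by (F2). Near the origin $D=\{u<0\}$. By (R3) and Proposition \ref{holder}, it consists there of $m$ corners of opening $\alpha_m(\Omega)$ with $C^{1,\nu}$ sides.

If $G_*\equiv A$, the point $y$ is interior to $D$. The origin is then the only singular point of $\partial D$, and $\nabla u$ is Lipschitz by (F1) and Proposition \ref{holder}. If $G_*=F_{A,B}$, then $D=\{u<c\}$ near $y$. In this case (R4) holds with $k=2\Lambda$, and Proposition \ref{saddle} shows that $D$ has two opposite corners of opening $\frac\pi2$ at $y$.

In both cases the compact set $\partial D$ is a finite union of $C^1$ arcs, on each of which $u$ is constant. By Section \ref{S21}, $D$ is a V-state with angular velocity $\Omega$. \qed

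\subsection{Proof of assertion (3)}
Let $u$ be given by \eqref{stream}, and suppose that $D$ has a corner of opening $\alpha\in(0,\pi)$ with $\alpha\neq\frac\pi2$. The argument is local, so we may move the vertex to the origin and assume that $u=0$ on the arcs issuing from it. Two of these arcs have independent tangents, so $\nabla u(0)=0$.

Consider the polynomials $Q_r$ of Lemma \ref{pot}(2). They remain bounded at two points of the unit circle whose angular distance tends to $\alpha$. Since $\sin2\alpha\neq0$, their coefficients remain bounded, and $|u|\leq Cr^2$ near $0$. A sequence of rescalings $r^{-2}u(r\,\cdot)$ therefore converges to a function $u_\infty$ with $|u_\infty|\leq Cr^2$. It vanishes on the tangent half-lines, and $\Delta u_\infty$ equals $A$ and $-B$ alternately on the $2n$ sectors that they bound.

For $\lambda>0$, the function $\lambda^{-2}u_\infty(\lambda z)-u_\infty(z)$ is harmonic and $O(r^2)$, so it is a homogeneous harmonic quadratic polynomial. It vanishes on two half-lines making the angle $\alpha$, and hence it is zero. Thus $u_\infty=r^2\varphi(\theta)$ with $\varphi\in C^1(\TT)$.

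Consider a sector on which $\Delta u_\infty=a\in\{A,-B\}$. Let $s$ be the angle measured from its first side, and let $-\kappa$ be the slope of $\varphi$ there. Then
$$\varphi=\sin s\,\Big(\frac a2\sin s-\kappa\cos s\Big).$$
On the given corner $\kappa=\frac A2\tan\alpha\neq0$. A sector ends either at $s=\pi$, where the slope is unchanged, or at a point with $\tan s=2\kappa/a$, where the slope is reversed. At most one sector has angle $\pi$. The number of sectors and the number of reversals are both even, so no sector has angle $\pi$.

Consequently, the sectors of $D$ have angles congruent to $\alpha$ modulo $\pi$. The other sectors have angles congruent to the number $\beta\in(0,\pi)$ defined by $B\tan\beta=A\tan\alpha$. At most one angle exceeds $\pi$, so $n(\alpha+\beta)\in\{\pi,2\pi\}$.

If $\alpha$ were obtuse, $\beta$ would be obtuse too, and $\pi<\alpha+\beta<2\pi$, which is impossible. Hence $\alpha$ and $\beta$ are acute, and $\alpha+\beta=2\pi/m$ for some integer $m\geq3$. Since $A/B=(1-2\Omega)/(2\Omega)$, this is equation \eqref{angle}. \qed

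\begin{thebibliography}{99}

\bibitem{ASW} J. Andersson, H. Shahgholian, G. S. Weiss, \emph{Uniform regularity close to cross singularities in an unstable free boundary problem}, Comm. Math. Phys. 296 (2010).

\bibitem{AW} J. Andersson, G. S. Weiss, \emph{Cross-shaped and degenerate singularities in an unstable elliptic free boundary problem}, J. Differential Equations 228 (2006).

\bibitem{BCGHM} V. Baroncini, J. C. Cantero, C. Garc\'ia, Z. Hassainia, J. Mateu, \emph{Uniformly rotating Euler configurations with multiple vorticity holes}, arXiv:2608.03654.

\bibitem{BC} A. Bertozzi, P. Constantin, \emph{Global regularity for vortex patches}, Comm. Math. Phys. 152 (1993).

\bibitem{B} J. Burbea, \emph{Motions of vortex patches}, Lett. Math. Phys. 6 (1982).

\bibitem{DZ} G. S. Deem, N. J. Zabusky, \emph{Vortex waves: stationary ``V states'', interactions, recurrence, and breaking}, Phys. Rev. Lett. 40 (1978).

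\bibitem{EJ1} T. M. Elgindi, I.-J. Jeong, \emph{Symmetries and critical phenomena in fluids}, Comm. Pure Appl. Math. 73 (2020); arXiv:1610.09701.

\bibitem{EJ2} T. M. Elgindi, I.-J. Jeong, \emph{On singular vortex patches, I: Well-posedness issues}, Mem. Amer. Math. Soc. 283 (2023); arXiv:1903.00833.

\bibitem{GPSY} J. G\'omez-Serrano, J. Park, J. Shi, Y. Yao, \emph{Symmetry in stationary and uniformly rotating solutions of active scalar equations}, Duke Math. J. 170 (2021).

\bibitem{HMW} Z. Hassainia, N. Masmoudi, M. H. Wheeler, \emph{Global bifurcation of rotating vortex patches}, Comm. Pure Appl. Math. 73 (2020).

\bibitem{HW} Z. Hassainia, M. H. Wheeler, \emph{Multipole vortex patch equilibria for active scalar equations}, SIAM J. Math. Anal. 54 (2022).

\bibitem{HM} T. Hmidi, J. Mateu, \emph{Degenerate bifurcation of the rotating patches}, Adv. Math. 302 (2016); arXiv:1510.04657.

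\bibitem{HM2} T. Hmidi, J. Mateu, \emph{Existence of corotating and counter-rotating vortex pairs for active scalar equations}, Comm. Math. Phys. 350 (2017).

\bibitem{HMV} T. Hmidi, J. Mateu, J. Verdera, \emph{Boundary regularity of rotating vortex patches}, Arch. Ration. Mech. Anal. 209 (2013).

\bibitem{HHMV} F. de la Hoz, T. Hmidi, J. Mateu, J. Verdera, \emph{Doubly connected V-states for the planar Euler equations}, SIAM J. Math. Anal. 48 (2016).

\bibitem{HTZ} D. Huang, J. Tong, X. Zheng, \emph{Uniformly rotating vortex patches with 90-degree corners}, arXiv:2608.13134.

\bibitem{KNS} D. Kinderlehrer, L. Nirenberg, J. Spruck, \emph{Regularity in elliptic free boundary problems I}, J. Analyse Math. 34 (1978).

\bibitem{MOV} J. Mateu, J. Orobitg, J. Verdera, \emph{Extra cancellation of even Calder\'on--Zygmund operators and quasiconformal mappings}, J. Math. Pures Appl. 91 (2009).

\bibitem{Mo} R. Monneau, \emph{On the number of singularities for the obstacle problem in two dimensions}, J. Geom. Anal. 13 (2003).

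\bibitem{O} E. A. Overman II, \emph{Steady-state solutions of the Euler equations in two dimensions II. Local analysis of limiting V-states}, SIAM J. Appl. Math. 46 (1986).

\bibitem{ST} N. Soave, S. Terracini, \emph{The nodal set of solutions to some elliptic problems: sublinear equations, and unstable two-phase membrane problem}, Adv. Math. 334 (2018).

\bibitem{WXZ} Y. Wang, X. Xu, M. Zhou, \emph{Degenerate bifurcations of two-fold doubly-connected uniformly rotating vortex patches}, arXiv:2212.01869.

\bibitem{WZZ} Y. Wang, G. Zhang, M. Zhou, \emph{Boundary regularity of uniformly rotating vortex patches and an unstable elliptic free boundary problem}, arXiv:2306.03498.

\bibitem{W} G. S. Weiss, \emph{A homogeneity improvement approach to the obstacle problem}, Invent. Math. 138 (1999).

\bibitem{WOZ} H. M. Wu, E. A. Overman II, N. J. Zabusky, \emph{Steady-state solutions of the Euler equations in two dimensions: rotating and translating V-states with limiting cases. I}, J. Comput. Phys. 53 (1984).

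\bibitem{XZ} Z. Xue, W. Zhan, \emph{Uniformly rotating vortex patches with arbitrarily many genuine holes}, arXiv:2608.19627.

\bibitem{Y} V. I. Yudovich, \emph{Non-stationary flows of an ideal incompressible fluid}, Zh. Vychisl. Mat. Mat. Fiz. 3 (1963).

\end{thebibliography}

\end{document}
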